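\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbf{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ZZ}{\mathcal{Z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title[Cauchy horizons for charged and massive fields]{Failure of $C^0$ strong cosmic censorship for charged and massive scalar fields in spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

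\begin{document}

\begin{abstract}
We study the spherically symmetric Einstein--Maxwell--Klein--Gordon system. For every value of the mass and of the charge of the scalar field, we find an open set of asymptotically flat initial data whose developments have a Cauchy horizon across which the metric extends continuously. The $C^0$ formulation of strong cosmic censorship is therefore false in all of these models, and for charged fields it is false for data on $\mathbb R^3$. Earlier results for massive or charged fields assumed decay and oscillation along the event horizon. We instead prove nonlinear stability of a range of Reissner--Nordstr\"om exteriors, with a scalar field that lies in $H^1$ along the event horizon, and we show that this property alone suffices in the interior.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The interior of a Reissner--Nordstr\"om black hole with mass $M$ and charge $0<|\ee|<M$ ends at a Cauchy horizon, beyond which spacetime continues but is no longer determined by its initial data. Strong cosmic censorship asserts that this is exceptional. In its \emph{$C^0$ formulation} \cite{Chr}, it says that the maximal development of generic asymptotically flat data has no extension as a Lorentzian manifold with continuous metric.

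We consider this conjecture for spherically symmetric solutions of the Einstein--Maxwell--Klein--Gordon system
\begin{equation}\label{EMKG}
\begin{gathered}
\mathrm{Ric}_{\mu\nu}-\tfrac12Rg_{\mu\nu}=2\mathbf T_{\mu\nu},\qquad
\nabla^\mu\mathbf F_{\mu\nu}=q\im(\bar\phi D_\nu\phi),\qquad D^\mu D_\mu\phi=\mm^2\phi,\\
\mathbf T_{\mu\nu}=\re(D_\mu\phi\overline{D_\nu\phi})-\tfrac12g_{\mu\nu}\big(D^\alpha\phi\overline{D_\alpha\phi}+\mm^2|\phi|^2\big)
+\mathbf F_{\mu\alpha}\mathbf F_\nu{}^\alpha-\tfrac14g_{\mu\nu}\mathbf F^{\alpha\beta}\mathbf F_{\alpha\beta}.
\end{gathered}
\end{equation}
Here $\mathbf F=dA$ and $D=\nabla+iqA$, and $\mm\geq0$ and $q\in\mathbb R$ are the mass and the charge of the field. When $q\ne0$, charged black holes can arise from data on $\mathbb R^3$, so that \eqref{EMKG} is a model for Cauchy horizons in gravitational collapse \cite{Kom}.

For $\mm=q=0$, the $C^0$ formulation was disproved by Dafermos \cite{D03,D05}, using the decay estimates of Dafermos and Rodnianski \cite{DR05}. To our knowledge, the problem has remained open for all other values of $(\mm,q)$; see \cite{V18,KV} and the survey \cite{V25}. There have been two obstacles. Nonlinear decay in the black hole exterior was not known. Moreover, the expected decay is not integrable in time, so that it does not by itself keep $\phi$ bounded in the interior.

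\subsection{Finite flux from monotonicity}\label{sec:mono}
Let $v$ be an Eddington--Finkelstein type coordinate along a sub-extremal event horizon $\Hh$. The area of $\Hh$ is increasing and bounded, and the Raychaudhuri equation turns this into
\begin{equation}\label{flux}
\int_\Hh|D_v\phi|^2\,dv<\infty.
\end{equation}
This does not suffice for a Cauchy horizon. There are interiors with $\phi$ a small nonzero constant along $\Hh$ which end at a spacelike singularity \cite{V24,LV}. Some control of the undifferentiated field is needed.

\subsection{Conditional results in the interior}
The following is a summary of the closest earlier results. It is not used in our proofs.

\begin{thmx}[Van de Moortel \cite{V18}, Kehle--Van de Moortel \cite{KV}; rough version]\label{thm:A}
Assume that $\Hh$ approaches a Reissner--Nordstr\"om horizon with $0<|\ee|<M$, and that $|\phi|+|D_v\phi|\lesssim v^{-s}$ along $\Hh$.
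\begin{enumerate}[(i)]
\item If $s>\frac12$, a Cauchy horizon emanates from timelike infinity.
\item The metric extends continuously across it if $s>1$, or if $s>\frac34$ and $\phi|_\Hh$ satisfies an oscillation condition.
\item For $q=0$ there are non-oscillating data for which a massive field is unbounded at the Cauchy horizon.
\end{enumerate}
\end{thmx}

Thus the $C^0$ formulation was known to fail \emph{provided that} the conjectured decay and oscillation along $\Hh$ hold.

\subsection{Exterior stability and continuous extendibility}
We settle the problem without establishing either of these properties.

\begin{theorem}[Rough version of Theorems \ref{thm:ext} and \ref{thm:int} and Corollary \ref{cor:scc}]\label{thm:rough}
Let $\mm\geq0$ and $q\in\mathbb R$, and consider \eqref{EMKG} in spherical symmetry.
\begin{enumerate}[(i)]
\item Consider a Reissner--Nordstr\"om black hole with $|\ee|<M$ and horizon radius $r_+$. Suppose that $|q\ee|<\mm r_+$, or that $\mm=0$ and $|q\ee|$ is small. Then small perturbations of its initial data converge, on bounded ranges of $r$, to a nearby Reissner--Nordstr\"om exterior, and
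\begin{equation}\label{H1}
\int_\Hh\big(|\phi|^2+|D_v\phi|^2\big)\,dv<\infty.
\end{equation}
\item Every black hole that satisfies \eqref{H1}, and whose horizon approaches a Reissner--Nordstr\"om horizon with $0<|\ee|<M$, has a piece of Cauchy horizon across which the metric extends continuously.
\item The $C^0$ formulation of strong cosmic censorship is false for two-ended data. If $q\neq0$, it is also false for data on $\mathbb R^3$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\mm\geq|q|$, then (i) covers the whole sub-extremal range. The case $q=\ee=0$ is the stability of Schwarzschild for the spherically symmetric Einstein--Klein--Gordon system. We obtain integrated local decay, but no pointwise rate.
\end{remark}

\begin{remark}
Part (ii) applies to all data in Theorem \ref{thm:A} with $s>\frac12$, including those for which $\phi$ is unbounded. For the latter, \cite{KV} announces a ``null contraction singularity'', which obstructs continuous extensions in double null coordinates. There is no conflict, because our extension uses other coordinates. We extend only the metric, which is what the $C^0$ formulation concerns.
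\end{remark}

\begin{remark}
Two of our tools come from the work of An and Gajic \cite{AG} on spacelike singularities. They take the area radius $r$ as the evolution variable and transport both upper and lower bounds from the horizon across the level sets of $r$, by Gr\"onwall and reverse Gr\"onwall inequalities. They then recover the metric from a renormalized equation for $\log(r\Omega^2)$. We run their upper bound argument in both directions from the horizon. Outwards, it combines with weighted energy estimates to prove \eqref{H1}. Inwards, the upper bound and the renormalized equation produce the Cauchy horizon.
\end{remark}

\subsection{Previous work}

\subsubsection{Black hole exteriors}
For $\mm=q=0$, nonlinear decay is proved in \cite{DR05}; see \cite{AKU} for the threshold of extremality. On a fixed Reissner--Nordstr\"om background, decay rates were obtained for weakly charged massless fields in \cite{V22} and for massive neutral fields in \cite{PSV}. Holzegel and Smulevici \cite{HS} proved the stability of Schwarzschild--anti-de Sitter for the spherically symmetric Einstein--Klein--Gordon system, where the decay is exponential. Like them, we use the Hawking mass as an energy.

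\subsubsection{Black hole interiors}
The a priori structure of the boundary for \eqref{EMKG} is due to Kommemi \cite{Kom}. For $\mm=q=0$, the Cauchy horizon is globally stable \cite{D14} and generically $C^2$-inextendible \cite{LO}. Conditional $C^2$-inextendibility for general $(\mm,q)$ is proved in \cite{V18,V21}. Particular one-ended charged black holes are constructed by gluing in \cite{KU}. For inextendibility between $C^0$ and $C^2$, see \cite{CS}. Our results are compatible with all of these weaker forms of the conjecture.

\subsubsection{Einstein equations without symmetry}
Dafermos and Luk \cite{DL} proved that vacuum black holes settling down to a rotating sub-extremal Kerr solution have a continuously extendible Cauchy horizon. For its singular nature, see \cite{LS}.

\subsection{\emph{Open problem}: the remaining black hole parameters}
Part (i) of Theorem \ref{thm:rough} does not cover $|q\ee|\geq\mm r_+>0$, nor large $|q\ee|$ when $\mm=0$. Part (ii) has no such restriction, so only the exterior problem remains in those cases.

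\section{Geometric preliminaries}

\subsection{Reissner--Nordstr\"om black holes}
For $|\ee|<M$, set
\[
f=1-\frac{2M}r+\frac{\ee^2}{r^2},\quad r_\pm=M\pm\sqrt{M^2-\ee^2},\quad
\omega_+=\frac{q\ee}{r_+},\quad\omega=q\ee\Big(\frac1{r_+}-\frac1r\Big).
\]
Then $(rf)'=1-\ee^2/r^2$ and
\begin{equation}\label{omegaf}
\frac{\omega^2}f=\omega_+^2\,\frac{r-r_+}{r-r_-}\leq\omega_+^2\qquad(r>r_-).
\end{equation}
We call $(M,\ee)$ \emph{admissible} in the following two cases:
\[
\text{(a)}\quad|\omega_+|<\mm,\qquad\qquad\text{(b)}\quad\mm=0\ \text{ and }\ |q\ee|\leq c_*(\ee/M).
\]
The continuous function $c_*:(-1,1)\to(0,1]$ is fixed in Section \ref{sec:cont}.

\subsection{The stationary profile}
The next lemma describes the linear field that is covariantly constant along the horizon. Put $U_0=\mm^2-iq\ee/r^2$.

\begin{lemma}\label{lm:ode}
There are smooth functions $\phi_*,\theta_*,\zeta_*$ on $(r_-,\infty)$, depending continuously on $(M,\ee,q\ee)$, with $\phi_*(r_+)=1$, $\theta_*(r_+)=0$ and
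\begin{equation}\label{ode}
\phi_*'=\frac{\zeta_*}r,\qquad\theta_*'=-\frac{f\zeta_*}r+rU_0\phi_*,\qquad
(f\zeta_*)'-2i\omega\zeta_*=-\frac{\theta_*}r+r\overline{U_0}\phi_*.
\end{equation}
If $\mm=q\ee=0$, then $(\phi_*,\theta_*,\zeta_*)=(1,0,0)$. In case (a), $\phi_*\neq0$ on $[r_+,\infty)$, and there
\[
\tfrac12(\theta_*-f\zeta_*)=-i\omega r\phi_*,\qquad\tfrac12(\theta_*+f\zeta_*)=zr\phi_*,
\]
where $z$ is real and $z\to k_*:=(\mm^2-\omega_+^2)^{1/2}$ as $r\to\infty$.
\end{lemma}
\begin{proof}
See Appendix \ref{app}.
\end{proof}

\section{System of equations}
We write $g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$ and $\mathbf F=\frac{Q\Omega^2}{2r^2}du\wedge dv$. Curves of constant $u$ are \emph{outgoing rays}, and curves of constant $v$ are \emph{ingoing rays}. Set
\[
\nu=\partial_ur,\qquad\lambda=\partial_vr,\qquad P=1-\frac{Q^2}{r^2}-\mm^2r^2|\phi|^2,\qquad U=\mm^2-\frac{iqQ}{r^2}.
\]

\subsection{Propagation and constraint equations}
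The system \eqref{EMKG} reduces to the following (see \cite{V18}):
\begin{gather}
\partial_u(r\lambda)=\partial_v(r\nu)=-\tfrac14\Omega^2P,\label{eq:r}\\
\partial_u\partial_v\log(r\Omega^2)=\frac{\Omega^2}{4r^2}\Big(1-\frac{3Q^2}{r^2}+\mm^2r^2|\phi|^2\Big)-2\re(D_u\phi\overline{D_v\phi}),\label{eq:Om}\\
\partial_u(\Omega^{-2}\nu)=-r\Omega^{-2}|D_u\phi|^2,\qquad\partial_v(\Omega^{-2}\lambda)=-r\Omega^{-2}|D_v\phi|^2,\label{eq:Ray}\\
D_u(rD_v\phi)=-\lambda D_u\phi-\tfrac14\Omega^2rU\phi,\qquad D_v(rD_u\phi)=-\nu D_v\phi-\tfrac14\Omega^2r\overline U\phi,\label{eq:phi}\\
\partial_uQ=-qr^2\im(\phi\overline{D_u\phi}),\qquad\partial_vQ=qr^2\im(\phi\overline{D_v\phi}).\label{eq:Q}
\end{gather}
Equation \eqref{eq:Om} is the charged version of the renormalized equation of \cite{AG}.

\subsection{The area radius as a variable}
We always have $\nu<0$ initially, and hence everywhere, by \eqref{eq:Ray}. Define
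\begin{gather*}
\kappa=-\frac{\Omega^2}{4\nu},\qquad F=\frac\lambda\kappa=g(\nabla r,\nabla r),\qquad K=\frac{P-F}r,\\
Y=\nu^{-1}\partial_u,\qquad L=\kappa^{-1}\partial_v,\qquad\zeta=rD_Y\phi,\qquad\theta=rD_L\phi.
\end{gather*}
Thus $Yr=1$, $Lr=F$, the Hawking mass is $\frac r2(1-F)$, and
\begin{equation}\label{bondi}
g=-4\kappa^2F\,dv^2+4\kappa\,dv\,dr+r^2g_{\mathbb S^2}.
\end{equation}
The equations above give
\begin{gather}
D_Y\phi=\frac\zeta r,\qquad D_Y(\kappa\theta)=\kappa\Big(-\frac{F\zeta}r+rU\phi\Big),\qquad D_L\zeta+K\zeta=-\frac\theta r+r\overline U\phi,\label{sys}\\
Y\log\kappa=\frac{|\zeta|^2}r,\qquad YQ=-qr\im(\phi\bar\zeta),\qquad Y(rF)=P-F|\zeta|^2,\label{Yeq}\\
L\log|\nu|=K,\qquad LQ=qr\im(\phi\bar\theta),\qquad L(rF)=FP-|\theta|^2.\label{Leq}
\end{gather}
Along a level set of $r$ we have $\frac d{dv}=\kappa(L-FY)$, so that
\begin{equation}\label{Teq}
\frac d{dv}(rF)=\kappa\big(F^2|\zeta|^2-|\theta|^2\big),\qquad\frac{dQ}{dv}=\kappa qr\im\big(\phi(\bar\theta+F\bar\zeta)\big).
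\end{equation}
We measure closeness to Reissner--Nordstr\"om by the condition
\begin{equation}\label{close}
r|F-f|+(1+|q|)|Q-\ee|+|\log\kappa|+r|\phi|\leq\delta.
\end{equation}
It implies $K=f'+O(\delta)$ and $U=U_0+O(\delta)$.

\subsection{The extension principle}
Apart from local well-posedness, we use one external result.

\begin{thmx}[Kommemi {\cite[Theorem 1.8]{Kom}}]\label{thm:B}
Suppose that a closed characteristic rectangle, with its future vertex removed, lies in the maximal development of smooth spherically symmetric data for \eqref{EMKG}. If it has finite spacetime volume, and $r$ is bounded on it between two positive constants, then the future vertex also lies in the development.
\end{thmx}

\section{Initial data}

\subsection{Cauchy data}
Fix admissible $(M,\ee)$ and $r_1\in[M,r_+)$. We consider smooth spherically symmetric Cauchy data containing an end $\Sigma$ which is parametrized by $r\in[r_1,\infty)$ and on which $\nu<0$. Nothing is assumed about the rest of the data. The tangent to $\Sigma$ has the form
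\[
\frac d{dr}=aL+(1-aF)Y,\qquad a=\kappa\frac{dv}{dr},
\]
with squared length $4a(1-aF)>0$. By \eqref{Yeq} and \eqref{Leq},
\begin{equation}\label{constr}
\frac{d(rF)}{dr}=P-a|\theta|^2-(1-aF)F|\zeta|^2,\qquad
\frac{dQ}{dr}=qr\im\big(\phi(a\bar\theta-(1-aF)\bar\zeta)\big).
\end{equation}
Let $n=0$ in case (a) and $n=\frac32$ in case (b). We call $\Sigma$ an \emph{$\epsilon$-perturbed end} if $\frac14\leq a\leq1$ and
\begin{multline}\label{data}
\big(|F-f|+|Q-\ee|\big)(r_1)+\sup_\Sigma\big(|\phi|^2+r^{-2}|\theta|^2+r^{-2}|\zeta|^2\big)\\
+\int_\Sigma r^n\big(|\theta|^2+|\zeta|^2+(1+\mm^2r^2)|\phi|^2\big)\,dr\leq\epsilon^2.
\end{multline}
The ingoing Kerr--Schild slices of Reissner--Nordstr\"om have $a=\frac12$ and $\epsilon=0$.

\begin{lemma}\label{lm:data}
Fix $R\geq2r_+$. For small $\epsilon$, the ingoing rays from $\Sigma\cap\{r\leq R\}$ reach $r=r_1$. If $\underline C$ denotes the segment $r_1\leq r\leq R$ of the last of them, then
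\[
r|F-f|+|Q-\ee|+r^2|\phi|^2\leq C\epsilon^2\ \text{ on }\Sigma\cup\underline C,\qquad|\phi|+|\zeta|\leq C\epsilon\ \text{ on }\underline C.
\]
\end{lemma}
\begin{proof}
In both cases \eqref{data} gives $\int_\Sigma r|\phi|(|\theta|+|\zeta|+|\phi|)\,dr\leq C\epsilon^2$. The bounds on $\Sigma$ follow by integrating \eqref{constr} and $\frac d{dr}(r^2|\phi|^2)$, with a continuity argument to keep $F$ bounded.

In the region bounded by $\Sigma$, $\{r=r_1\}$ and the last ray, normalize $v$ by $\kappa|_\Sigma=1$. Its range then has length at most $R$. As long as \eqref{close} holds with small $\delta$, the curve $\{r=r_1\}$ is spacelike and \eqref{sys} is a linear system with bounded coefficients. The function $4v-r$ increases at rate at least $1$ along $L$ and along $-Y$, and Gr\"onwall's inequality in this variable gives $|\phi|+|\theta|+|\zeta|\leq C\epsilon$. Then \eqref{Yeq} gives the remaining bounds and improves \eqref{close}. We conclude by continuity and Theorem \ref{thm:B}.
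\end{proof}

\subsection{Data on the event horizon}
For the interior problem we take smooth characteristic data, with $\nu<0$, on an outgoing ray $\Hh=\{u=u_\Hh\}$ and on an ingoing segment to the future of its initial sphere. We normalize $v$ by $\kappa|_\Hh=1$. Given any $|\ee|<M$, admissible or not, we say that $\Hh$ \emph{settles to $(M,\ee)$ in $H^1$} if $v$ ranges over $[0,\infty)$ and
\begin{equation}\label{hdata}
\lim_{v\to\infty}(r,F,Q)|_\Hh=(r_+,0,\ee),\qquad\int_\Hh\big(|\phi|^2+|D_v\phi|^2\big)\,dv<\infty.
\end{equation}

\section{Precise statements of the main theorems}

\begin{theorem}\label{thm:ext}
Let $(M,\ee)$ be admissible and $r_1\in[M,r_+)$. There are $\epsilon_0,C>0$ such that the following holds for all data with an $\epsilon$-perturbed end $\Sigma$, where $0<\epsilon\leq\epsilon_0$. Every ingoing ray from $\Sigma$ reaches $r=r_1$. With $v$ normalized by $\kappa|_{r=r_+}=1$ and a suitable choice of origin, $v\to\infty$ along $\Sigma$, and in $\RR=J^+(\Sigma)\cap\{v\geq0,\ r\geq r_1\}$:
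\begin{enumerate}[(i)]
\item $r|F-f|+|Q-\ee|+|\log\kappa|+r^2|\phi|^2\leq C\epsilon^2$.
\item There are $M_f,\ee_f$ with $|M_f-M|+|\ee_f-\ee|\leq C\epsilon^2$ such that, for every $R'<\infty$,
\[
\phi\to0,\qquad\kappa\to1,\qquad Q\to\ee_f,\qquad F\to1-\frac{2M_f}r+\frac{\ee_f^2}{r^2}
\]
as $v\to\infty$, uniformly in $r\leq R'$. Moreover $\iint_{r\leq R'}(|\phi|^2+|\theta|^2+|\zeta|^2)\,dr\,dv<\infty$.
\item There is an event horizon $\Hh$, and it settles to $(M_f,\ee_f)$ in $H^1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:int}
Let $\mm\geq0$, $q\in\mathbb R$ and $0<|\ee|<M$, and suppose that $\Hh$ settles to $(M,\ee)$ in $H^1$. Then, for some $u_1>u_\Hh$, the solution exists on $[u_\Hh,u_1]\times[0,\infty)$. For $u\in(u_\Hh,u_1)$, the quantity
\[
\rho(u,v)=-\int_v^\infty\Omega^2(u,v')\,dv'
\]
is finite. In the coordinates $(u,\rho)$, the metric extends as a continuous Lorentzian metric across the Cauchy horizon $\{\rho=0\}$.
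\end{theorem}

To speak of genericity, we give the spherically symmetric data any topology in which, for every $\epsilon>0$, the data with an $\epsilon$-perturbed end form a neighbourhood of those with an exact Kerr--Schild end. The usual weighted $C^k$ and Sobolev topologies have this property once their norms control \eqref{data}.

\begin{corollary}\label{cor:scc}
For every $\mm\geq0$ and $q\in\mathbb R$ there is a nonempty open set of smooth, complete, two-ended asymptotically flat data whose maximal developments are future $C^0$-extendible. If $q\ne0$, there is also such a set of data on $\mathbb R^3$, with no anti-trapped spheres.
\end{corollary}

\section{Main ideas in the proofs of Theorems \ref{thm:ext} and \ref{thm:int}}

\subsection{Bounded $r$}
Outgoing rays move away from $r=r_+$ on both sides. Together with the red-shift, this makes \eqref{sys} an evolution problem in $|r-r_+|$. As in \cite{AG}, which builds on \cite{D05,AZ}, we apply Gr\"onwall's inequality in $r$ to a weighted supremum. We have no decay rate, so we replace the weight $v^{-p}$ of \cite{AG} by an exponential average of the solution itself. This imitates the frequency envelopes of \cite{Tao}.

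\subsection{Lower bounds}
Suppose that $\int|\phi|^2dv$ were much larger than the flux \eqref{flux} at $r=r_+$. Then $\phi$ would be close in $L^2$ to a slowly varying multiple of $\phi_*$, out to a large radius $R$. The profile $r\phi_*$ grows, and we show that such growth at $r=R$ is incompatible with the energy available in $r\geq R$. For $\mm>0$ we use an exponentially weighted current, in the spirit of Kato's growth estimates \cite{Kato}. It takes the place of the reverse Gr\"onwall inequality of \cite{AG}, and its uncontrolled nonlinear terms have a good sign by \eqref{eq:Ray}. For $\mm=0$ we use the $r^p$ method \cite{DR10}, as was done on a fixed background in \cite{V22}.

\subsection{Blue-shift region}
At time $t$ after entering this region, square integrability gives $|\phi|\lesssim\eta(1+\sqrt t)$, with $\eta$ small. The last term of \eqref{eq:Om} then changes $\log\Omega^2$ by $O(\eta^2t)$, so $\Omega^2$ still decays exponentially. The delicate point is the lower bound on $r$, for which we can afford no loss. We estimate $\lambda$ on a curve adapted to the envelope, a variant of the logarithmic curve of \cite{D05}.

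\subsection{The extension}
We use the affine parameter $\rho$ as a coordinate, as Galloway and Ling \cite{GL} do for two-dimensional cosmologies. Continuity of the metric then requires only that $r$ converge and that $\partial_u\rho\to0$. Polynomial growth of $\partial_u\log\Omega^2$ is harmless.

\section{Estimates away from the Cauchy horizon}
By scaling we take $M=1$. The quantities $q\ee$, $\mm r_+$ and $\ee/M$ are scale invariant.

\subsection{A Gr\"onwall inequality in $r$}\label{sec:gron}
Fix $r_a\in(r_-,r_+)$. We consider compact regions $\mathcal N$ with a reference curve $\mathcal C$, of two types:
\begin{enumerate}
\item[(E)] $\mathcal N=\{r_a\leq r\leq r_b,\ 0\leq v\leq V\}$ with $r_b\geq2r_+$, and $\mathcal C=\{r=r_+\}$;
\item[(I)] $\mathcal N=\{r\geq r_a,\ u_\Hh\leq u\leq u_1,\ 0\leq v\leq V\}$, and $\mathcal C=\Hh$, on which $|r-r_+|\leq\delta$.
\end{enumerate}
We assume \eqref{close} in $\mathcal N$ and $\kappa=1$ on $\mathcal C$. Let $\sigma=f'(r_+)/8$. For small $\delta$, there are $s_0>0$, independent of $\delta$, and $\delta'\in[\delta,C\delta]$ such that
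\begin{equation}\label{signs}
\kappa K\geq2\sigma\ \text{ if }|r-r_+|\leq s_0,\qquad(r-r_+)F>0\ \text{ if }|r-r_+|\geq\delta'.
\end{equation}
For a continuous function $W(v)\geq0$ and $b>0$, define the \emph{envelope} $w$ of $(W,b)$ by
\[
w(v)^2=b^2e^{-2\sigma v}+\int_0^ve^{-2\sigma(v-s)}W(s)^2\,ds.
\]
The function $e^{\sigma v}w$ is nondecreasing. By Fubini and Cauchy--Schwarz,
\begin{equation}\label{env}
\sup_{[0,V]}w^2+\int_0^Vw^2\leq C\Big(b^2+\int_0^VW^2\Big),\qquad\int_0^ve^{-2\sigma(v-s)}(W+w)(s)\,ds\leq Cw(v).
\end{equation}
If $W\in L^2(0,\infty)$, then $w\to0$.

\begin{lemma}\label{lm:gron}
Suppose that the fields $\chi_0,\chi_1,\chi_2$ satisfy
\begin{align*}
|D_Y\chi_0|+|D_Y\chi_1|&\leq C_0r\big(|\chi_0|+|\chi_1|+|\chi_2|+W\big),\\
|D_L\chi_2+K\chi_2|&\leq C_0r\big(|\chi_0|+|\chi_1|+W\big)
\end{align*}
in $\mathcal N$, that $|\chi_0|+|\chi_1|\leq W$ on $\mathcal C$, and that $|\chi_2|\leq b$ on $\{v=0\}$. If $\delta$ is small, depending on $C_0$ and $r_a$ but not on $r_b$, then
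\[
|\chi_2|\leq Cw,\qquad|\chi_0|+|\chi_1|\leq C(W+w),
\]
with $C$ independent of $V$, $W$, $b$ and $\delta$.
\end{lemma}
\begin{proof}
For $s\geq\delta'$, let $\mathcal N_s=\mathcal N\cap\{|r-r_+|\leq s\}$ and $\ZZ(s)=\sup_{\mathcal N_s}|\chi_2|/w<\infty$. Integrating the first inequality along ingoing rays from $\mathcal C$ gives
\begin{equation}\label{ing}
|\chi_0|+|\chi_1|\leq CW+Cw\Big(\delta'\ZZ(\delta')+\int_{\delta'}^s\ZZ\Big)\quad\text{in }\mathcal N_s.
\end{equation}
By \eqref{signs}, the outgoing ray through a point of $\mathcal N_s$ remains in $\mathcal N_s$ when followed back to $v=0$. It spends a bounded $v$-interval in $|r-r_+|\geq s_0$, where $|F|$ is bounded below. Along it, therefore,
\[
\exp\Big(-\int_{v'}^v\kappa K\Big)\leq Ce^{-2\sigma(v-v')}.
\]
We integrate the second inequality along this ray and use \eqref{ing} and \eqref{env}:
\[
\ZZ(s)\leq C+C\delta'\ZZ(\delta')+C\int_{\delta'}^s\ZZ.
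\]
At $s=\delta'$ the constant does not depend on $r_b$, and we obtain $\ZZ(\delta')\leq C$ for small $\delta$. Gr\"onwall's inequality now bounds $\ZZ$, and \eqref{ing} gives the second estimate.
\end{proof}

\begin{proposition}\label{prop:near}
Let $W=(|\phi|+|\theta|)|_{\mathcal C}$, and suppose that $|\phi|+|\zeta|\leq b$ on $\{v=0\}$. Then, in $\mathcal N$,
\[
|\phi|+|\zeta|\leq Cw,\qquad|\theta|\leq C(W+w).
\]
\end{proposition}
\begin{proof}
By \eqref{sys}, Lemma \ref{lm:gron} applies to $(\phi,\kappa\theta,\zeta)$. This bounds $\zeta$ and $\theta$. Along $\mathcal C$ we then have $\frac d{dv}|\phi|+2\sigma|\phi|\leq C(W+w)$, so $|\phi|\leq Cw$ there by \eqref{env}. The equation $D_Y\phi=\zeta/r$ extends this to $\mathcal N$.
\end{proof}

\subsection{Bootstrap assumptions in the exterior}
We now take Cauchy data as in Theorem \ref{thm:ext}. The constants are chosen in the order $R$, $c_*$, $\delta$, $\epsilon$. The radius $R$ is fixed in Proposition \ref{prop:far}. Replacing $\epsilon$ by a fixed multiple, we may assume that Lemma \ref{lm:data} holds with $C=1$.

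Normalize $v$ by $v=0$ on $\underline C$ and $\kappa=1$ on $\{r=r_+\}$, and write $\Sigma\cap\{r\geq R\}$ as $\{r=r_\Sigma(v)\}$. Our \textbf{bootstrap assumption} is that the development contains
\[
\RR_V=\{0\leq v\leq V,\ r_1\leq r\leq r_\Sigma(v)\}
\]
and that \eqref{close} holds there. We use Section \ref{sec:gron} with $r_a=r_1$, $r_b=R$ and $b=\epsilon$, and set
\begin{gather*}
W=(|\phi|+|\theta|)|_{r=r_+},\qquad W_1=|\theta|\big|_{r=r_+},\qquad E(v)=\int_R^{r_\Sigma(v)}\big(|\zeta|^2+\mm^2r^2|\phi|^2\big)(v,r)\,dr,\\
\XX=\epsilon^2+\int_0^VW^2dv+\sup_{[0,V]}E.
\end{gather*}
By Proposition \ref{prop:near} and \eqref{env}, for $r_1\leq r\leq R$,
\begin{equation}\label{nearX}
\sup_{v\leq V}\big(|\phi|^2+|\zeta|^2\big)+\int_0^V\big(|\phi|^2+|\theta|^2+|\zeta|^2\big)\,dv\leq C\XX.
\end{equation}
Our aim is $\XX\leq C\epsilon^2$. Constants $c,C>0$ are independent of $V$, $\delta$, $\epsilon$ and $r_1$. In case (b) they are also independent of $q$, since $|q\ee|\leq1$ and $|q||Q-\ee|\leq\delta$, and they are locally uniform in $\ee\in(-1,1)$.

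\subsection{Estimates for large $r$}
Write $\psi=r\phi$ and $\mathcal D=\RR_V\cap\{r\geq R\}$.

\begin{proposition}\label{prop:far}
For a suitable $R$, and for $c_*$ small, there is a Hermitian form $\BB$ on $\mathbb C^3$, with constant coefficients bounded by $C$, such that
\begin{gather}
\BB(\phi_*,\theta_*,\zeta_*)|_{r=R}\leq-c,\label{Bneg}\\
\int_0^V\BB(\phi,\theta,\zeta)|_{r=R}\,dv\geq-C\big(\epsilon^2+E(V)+\delta\XX\big).\label{Bpos}
\end{gather}
\end{proposition}

\begin{proof}[Proof in case (a)]
We work with the two-dimensional metric $\mathfrak g=-\Omega^2du\,dv$. Until $R$ is fixed, constants do not depend on it. Let
\[
X=\nabla r=\tfrac12(L+FY),\qquad T=\tfrac12(L-FY).
\]
These are orthogonal, with $\mathfrak g(X,X)=-\mathfrak g(T,T)=F$. By \eqref{eq:r} and \eqref{eq:phi},
\[
\Box_{\mathfrak g}r=K,\qquad D^aD_a\psi=(\mm^2+K/r)\psi.
\]
By \eqref{close}, $F=1+O(r^{-1})$ and $K=O(r^{-1})$ in $\mathcal D$. Put $k=\frac12k_*+r^{-1/2}$, so that $k<\mm$ for large $R$, and let $\chi=\psi\exp(-\int_R^rk)$. Then
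\begin{equation}\label{conj}
D^aD_a\chi=-2kD_X\chi+(\mm^2-k^2)\chi+O(r^{-1})\chi.
\end{equation}
Define
\[
S_{ab}=\re(D_a\chi\overline{D_b\chi})-\tfrac12\mathfrak g_{ab}D^c\chi\overline{D_c\chi},\qquad
J_a=S_{ab}X^b-\tfrac12(\mm^2-k^2)|\chi|^2F^{-1}X_a,
\]
so that
\[
2\mathfrak g(J,X)=|D_X\chi|^2+|D_T\chi|^2-(\mm^2-k^2)|\chi|^2.
\]

Two terms in $\dv J$ have a sign by \eqref{eq:Ray}. First, $S^{uv}=0$ and $S^{uu},S^{vv}\geq0$, while $\nabla_u\nabla_ur\leq0$ and $\nabla_v\nabla_vr\leq0$. Hence $S^{ab}\nabla_a\nabla_br\leq0$. Second,
\[
\dv(F^{-1}X)=\frac1{2\Omega^2}\Big(\partial_u\frac{\Omega^2}\nu+\partial_v\frac{\Omega^2}\lambda\Big)\geq0.
\]
The commutator $[D_a,D_b]=iq\mathbf F_{ab}$ gives
\[
X^b\nabla^aS_{ab}=\re(D^aD_a\chi\,\overline{D_X\chi})+O(r^{-2})|\chi||D_T\chi|.
\]
We insert \eqref{conj}. The terms $(\mm^2-k^2)\re(\chi\overline{D_X\chi})$ from the two parts of $J$ cancel up to the factor $1-F^{-1}=O(r^{-1})$. Therefore
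\[
\dv J\leq-2k|D_X\chi|^2+kk'|\chi|^2+Cr^{-1}|\chi||D_X\chi|+Cr^{-2}|\chi||D_T\chi|.
\]
Let $\tilde J=(1+r^{-1})J$. Its divergence contains the additional term $-r^{-2}\mathfrak g(J,X)$, which absorbs $D_T\chi$. By Young's inequality,
\[
\dv\tilde J\leq\big(-\tfrac14k_*r^{-3/2}+Cr^{-2}\big)|\chi|^2\leq0\quad\text{in }\mathcal D
\]
if $R$ is large.

With $f$ and $k$ evaluated at $R$, set
\[
\BB(\phi,\theta,\zeta)=\big|\tfrac12(\theta+f\zeta)+f\phi-kfR\phi\big|^2+\big|\tfrac12(\theta-f\zeta)\big|^2-(\mm^2-k^2)R^2|\phi|^2.
\]
This is $2\mathfrak g(J,X)$ at $r=R$, with $F$ replaced by $f$. By Lemma \ref{lm:ode},
\[
\frac{\BB(\phi_*,\theta_*,\zeta_*)}{R^2|\phi_*|^2}=\Big(z+\frac fR-kf\Big)^2+\omega^2-\mm^2+k^2\longrightarrow-\frac{k_*^2}2\qquad(R\to\infty).
\]
We fix $R$ so large that \eqref{Bneg} holds as well.

In the coordinates $(v,r)$ we have $\kappa\dv\tilde J=\partial_v(\kappa\tilde J^v)+\partial_r(\kappa\tilde J^r)$, where $J^r=\mathfrak g(J,X)$ and
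\[
\kappa J^v=\tfrac12\mathfrak g(J,Y)=\tfrac14\big(F|D_Y\chi|^2-(\mm^2-k^2)F^{-1}|\chi|^2\big).
\]
Integrate over $\mathcal D$. The flux through $\{v=V\}$ is bounded by $CE(V)$, and the flux through $\Sigma$ by $C\epsilon^2$. Hence
\[
\int_0^V\kappa\,\mathfrak g(J,X)|_{r=R}\,dv\geq-C\big(\epsilon^2+E(V)\big).
\]
Replacing $\kappa$ by $1$ and $F$ by $f$ costs $C\delta\XX$, by \eqref{nearX}. This proves \eqref{Bpos}.
\end{proof}

\begin{proof}[Proof in case (b)]
Until $R$ is fixed, all constants are absolute. Let $\Theta=D_v\psi=\kappa(\theta+F\phi)$. By \eqref{eq:r} and \eqref{eq:phi},
\[
D_Y\Theta=\kappa(U+K/r)\psi.
\]
Since $\mm=0$, we have $|K|\leq Cr^{-2}$. Hence $|U+K/r|\leq\alpha r^{-2}$ in $\mathcal D$, with $\alpha=|q\ee|+\delta+C/R$.

Fix $u'$ and let $\mathcal D'=\mathcal D\cap\{u\leq u'\}$. The ingoing segments in $\mathcal D'$ start on $\Sigma$ and end on a curve $\Gamma\subset\{r=R\}\cup\{u=u'\}$. Integrating $Y(r^{3/2}|\Theta|^2)$ against $dr\,dv$ gives
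\[
\int_\Gamma r^{3/2}|\Theta|^2dv+\frac32\iint_{\mathcal D'}r^{1/2}|\Theta|^2\leq C\epsilon^2+C\alpha\iint_{\mathcal D'}\big(r^{1/2}|\Theta|^2+r^{-3/2}|\psi|^2\big).
\]
The outgoing segments in $\mathcal D'$ start on $\{r=R\}$ or on $\Sigma$. On each of them, Hardy's inequality reads
\[
\int r^{-3/2}|\psi|^2dr\leq4r^{-1/2}|\psi|^2\big|_{\rm start}+16\int r^{1/2}\lambda^{-2}|\Theta|^2dr.
\]
Here $\lambda$ is comparable to $1$. By \eqref{Leq} and $|K|\leq Cr^{-2}$, $|\nu|$ is comparable to its starting value. We multiply by that value and integrate in $u$. We have $dr\,dv=|\nu|\,du\,dv$, while $|\nu\,du|$ equals $\lambda\,dv$ on $\{r=R\}$ and $(1-aF)\,dr$ on $\Sigma$. Thus
\[
\iint_{\mathcal D'}r^{-3/2}|\psi|^2\leq C\epsilon^2+CR^{3/2}\int_0^V|\phi|^2\big|_{r=R}\,dv+C\iint_{\mathcal D'}r^{1/2}|\Theta|^2.
\]
We fix $R\geq8$ large and take $c_*$ and $\delta$ small. Then $\alpha$ is small enough to give
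\begin{equation}\label{rp}
\int_\Gamma r^{3/2}|\Theta|^2dv\leq C\epsilon^2+\tfrac14R^{3/2}\int_0^V|\phi|^2\big|_{r=R}\,dv.
\end{equation}

Let $\BB=\frac14|\phi|^2-|\theta+f(R)\phi|^2$. Choosing $u'$ so that $\mathcal D'=\mathcal D$, and using \eqref{nearX}, we obtain \eqref{Bpos}. Since $f(R)\geq\frac34$, we have $\BB(1,0,0)\leq-\frac5{16}$. So \eqref{Bneg} holds for small $c_*$, by Lemma \ref{lm:ode}.
\end{proof}

\begin{proposition}\label{prop:metric}
In $\RR_V$,
\[
|Q-\ee|\leq\epsilon^2+C|q|\XX,\qquad r^2|\phi|^2+|\log\kappa|\leq C\XX,\qquad r|F-f|\leq C(1+|q|)\XX.
\]
\end{proposition}
\begin{proof}
For $r\leq R$, integrate \eqref{Teq} along $\{r=r_+\}$ and then \eqref{Yeq} along ingoing rays, using \eqref{nearX}.

In $\mathcal D$ we first bound $\psi$ and $Q$. In case (a), integrate $Y|\psi|^2=2\re(\bar\psi(\zeta+\phi))$ and $YQ$ from $r=R$. The integrals are at most $CE$ and $C|q|E$. In case (b), \eqref{rp} and Cauchy--Schwarz give $\int|\Theta|\,dv\leq C\XX^{1/2}$ on each outgoing segment in $\mathcal D$. We then integrate $D_v\psi=\Theta$ and $\partial_vQ=q\im(\psi\bar\Theta)$ from its starting point.

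In both cases the bounds for $\kappa$ and $F$ now follow from \eqref{Yeq}, the last equation of which reads
\begin{equation}\label{YF}
Y\big(r(f-F)\big)=F|\zeta|^2+\mm^2r^2|\phi|^2+\frac{Q^2-\ee^2}{r^2}.\qedhere
\end{equation}
\end{proof}

\subsection{Control of the undifferentiated field}

\begin{proposition}\label{prop:obs}
We have
\[
\int_0^VW^2dv\leq C\Big(\epsilon^2+\int_0^VW_1^2dv+E(V)+\delta\XX\Big).
\]
\end{proposition}
\begin{proof}
We work in $r_1\leq r\leq R$ and put $\tilde W=W_1+\delta(W+w)$. Define $h$ by $D_Yh=0$ and $h=\phi$ on $\{r=r_+\}$. Then $|h|$ depends only on $v$, and $W=|h|+W_1$.

On $\{r=r_+\}$ we have $D_vh=(\theta-F\zeta)/r=O(\tilde W)$, since $|F|\leq\delta$ there. From $[D_u,D_v]=iqQ\Omega^2/(2r^2)$ we get
\[
D_Y(D_vh+2i\omega h)=-2iq(\kappa Q-\ee)r^{-2}h=O(\delta W).
\]
Since $\omega(r_+)=0$, it follows that $D_Lh=-2i\omega h+O(\tilde W)$.

Now let
\[
\chi_0=\phi-h\phi_*,\qquad\chi_1=\kappa\theta-h\theta_*,\qquad\chi_2=\zeta-h\zeta_*.
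\]
Note that $D_L(h\zeta_*)=(D_Lh)\zeta_*+hF\zeta_*'$. We subtract $h$ times \eqref{ode} from \eqref{sys}, and use \eqref{close} and Proposition \ref{prop:near}:
\begin{gather*}
D_Y\chi_0=\frac{\chi_2}r,\qquad D_Y\chi_1=-\frac{f\chi_2}r+rU_0\chi_0+O(\tilde W),\\
D_L\chi_2+K\chi_2=-\frac{\chi_1}r+r\overline{U_0}\chi_0+O(\tilde W).
\end{gather*}
On $\{r=r_+\}$ we have $\chi_0=0$ and $|\chi_1|=W_1$. On $\{v=0\}$ we have $|\chi_2|\leq C\epsilon$. Lemma \ref{lm:gron}, applied with $(\tilde W,C\epsilon)$, and \eqref{env} give
\[
\sum_j\int_0^V|\chi_j|^2\big|_{r=R}\,dv\leq C\Big(\epsilon^2+\int_0^VW_1^2dv+\delta\XX\Big).
\]
At $r=R$, \eqref{Bneg} and Young's inequality give
\[
\BB(\phi,\theta,\zeta)\leq-\tfrac c2|h|^2+C\sum_j|\chi_j|^2+C\delta^2|\theta|^2.
\]
Integrating this and using \eqref{Bpos} yields the required bound on $\int_0^V|h|^2dv$.
\end{proof}

\subsection{The energy estimate}
Let $\mu=\delta$ in case (a) and $\mu=\delta+|q\ee|$ in case (b).

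\begin{proposition}\label{prop:energy}
For $0\leq v\leq V$, we have $\int_0^vW_1^2+E(v)\leq C(\epsilon^2+\mu\XX)$.
\end{proposition}
\begin{proof}
In case (a) we combine mass and charge as in the first law of black hole mechanics (compare \cite{HW}):
\[
G=r(f-F)-2\ee(Q-\ee)\big(r_+^{-1}-r^{-1}\big).
\]
By \eqref{YF}, \eqref{Yeq} and \eqref{omegaf}, for $r\geq r_+$,
\begin{align*}
YG&=F|\zeta|^2+\mm^2r^2|\phi|^2+\frac{(Q-\ee)^2}{r^2}+2\omega r\im(\phi\bar\zeta)\\
&\geq\Big(1-\frac{|\omega_+|}\mm\Big)\big(f|\zeta|^2+\mm^2r^2|\phi|^2\big)-\delta|\zeta|^2.
\end{align*}
In case (b) we take $G=r(f-F)$. By \eqref{YF} and Proposition \ref{prop:metric},
\[
YG\geq(f-\delta)|\zeta|^2-\frac{2|\ee||Q-\ee|}{r^2}\geq(f-\delta)|\zeta|^2-\frac{C(\epsilon^2+|q\ee|\XX)}{r^2}.
\]
In both cases $|G|\leq C\epsilon^2$ on $\Sigma\cup\underline C$. Integrating along the ingoing ray from $r_+$ to $\Sigma$, and using \eqref{nearX}, we find
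\[
G|_{r=r_+}(v)+cE(v)\leq C(\epsilon^2+\mu\XX).
\]
On $\{r=r_+\}$, \eqref{Teq} gives $\frac d{dv}G=W_1^2-F^2|\zeta|^2$. Hence $G|_{r=r_+}(v)\geq\int_0^vW_1^2-C(\epsilon^2+\delta\XX)$, and the claim follows.
\end{proof}

\subsection{A continuity argument}\label{sec:cont}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Propositions \ref{prop:obs} and \ref{prop:energy} give $\XX\leq C\epsilon^2+C\mu\XX$. Choose $c_*$ and $\delta$ so that $C\mu\leq\frac12$. The constants in case (b) are locally uniform in $\ee$, so $c_*$ can be taken continuous. Then $\XX\leq C\epsilon^2$. For small $\epsilon$, Proposition \ref{prop:metric} therefore gives \eqref{close} with $\delta/2$ in place of $\delta$.

Consider the set of $s\geq R$ such that the bootstrap assumption holds up to the ingoing ray from $\Sigma\cap\{r=s\}$. It contains $R$ by Lemma \ref{lm:data} and \eqref{Yeq}. It is open by the improvement just obtained and because $\nu<0$. To see that it is closed, note that $\{r=r_1\}$ is spacelike. So the region between $\Sigma$, $\{r=r_1\}$ and the limiting ray is a past set in $J^+(\Sigma)$. On it $r$ is bounded above and below, and the volume is finite by \eqref{bondi}. By Theorem \ref{thm:B}, its closure lies in the development. Finally, $dv=\kappa^{-1}a\,dr$ on $\Sigma$, so $v\to\infty$ along $\Sigma$. This proves (i), and also
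\[
\int_0^\infty W^2dv\leq C\epsilon^2.
\]

For (ii), apply Proposition \ref{prop:near} with $r_b=\max(R,R')$, starting from an ingoing ray on which $r_\Sigma\geq r_b$. This gives the integrated bound, and it shows that $\phi,\zeta\to0$ uniformly in $r\leq R'$. By \eqref{Teq}, $Q$ and $F$ have limits along $\{r=r_+\}$, which define $\ee_f$ and $M_f$. The remaining limits follow from \eqref{Yeq}.

For (iii), consider the outgoing rays from $\underline C$. Those that enter $\{r>r_++\delta'\}$ and those that enter $\{r<r_+-\delta'\}$ form nonempty open sets, which are disjoint by \eqref{signs}. The first kind reach $r=\infty$, and the second kind become trapped. Some ray $\Hh$ belongs to neither set. It is unique, because between two such rays $|\nu|$ would grow exponentially, by \eqref{Leq} and \eqref{signs}. Thus $\Hh$ is the event horizon.

Let $f_f$ be the limit of $F$ in (ii). Along $\Hh$ we have $\frac{dr}{dv}=f_f(r)+o(1)$, and $f_f$ is strictly increasing near $r_+$. If $r$ were at a fixed distance from the outer zero of $f_f$ at arbitrarily late times, then $\Hh$ would leave $|r-r_+|\leq\delta'$. So $r$ tends to this zero and $F\to0$. Proposition \ref{prop:near} gives the integral bound in \eqref{hdata}. Since $\kappa$ is comparable to $1$, these properties survive the renormalization of $v$ on $\Hh$.
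\end{proof}

\subsection{The interior up to $r=r_0$}
We turn to Theorem \ref{thm:int}. From here on, constants may depend on $\ee,\mm,q$. Let
\[
4\beta=|f'(r_-)|=\frac{\ee^2}{r_-^3}-\frac1{r_-}>0.
\]
Choose $r_0>r_-$ close to $r_-$, and put $\eta=|f(r_0)|$.

\begin{proposition}\label{prop:gamma}
If $u_1-u_\Hh$ is small, the solution exists for $u\leq u_1$ as long as $r\geq r_0$, and every outgoing ray with $u_\Hh<u\leq u_1$ reaches the spacelike curve $\gamma=\{r=r_0\}$. Relabel $u$ so that $\gamma=\{u+v=0,\ v\geq v_1\}$. There is a continuous function $H(v)\geq0$ with $\|H\|_{L^2(v_1,\infty)}\leq\eta$ such that, on $\gamma$,
\begin{equation}\label{gammadata}
\begin{gathered}
-2\eta\leq\nu=\lambda<0,\qquad2\eta\leq\Omega^2\leq8\eta,\qquad|\phi|+|Q-\ee|\leq\eta,\\
|\phi|+|rD_u\phi|+|rD_v\phi|\leq H,\qquad\partial_v\log(r\Omega^2)\leq-3\beta+H.
\end{gathered}
\end{equation}
\end{proposition}
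\begin{proof}
Constants in this proof may depend on $r_0$. By \eqref{hdata}, $\phi\to0$ and $K\to f'(r_+)>0$ along $\Hh$. The last equation of \eqref{sys} has a square integrable right-hand side there, so $\zeta\to0$ as well. Let $\epsilon>0$. We move the origin of $v$ to a late time and decrease $u_1$, using local existence near a compact part of $\Hh$. We may then assume that $\|W\|_{L^2}\leq\epsilon$, where $W=(|\phi|+|\theta|)|_\Hh$, and that
\[
|r-r_+|+|F|+|Q-\ee|+|\phi|+|\zeta|\leq\epsilon\quad\text{on }\Hh\cup\{v=0\}.
\]

Assume \eqref{close} in a region of type (I), with $r_a=r_0$ and a fixed small $\delta$. Proposition \ref{prop:near} gives $|\phi|+|\zeta|\leq Cw\leq C\epsilon$. Then \eqref{Yeq} gives \eqref{close} with $C\epsilon$ in place of $\delta$. By continuity and Theorem \ref{thm:B}, these bounds hold for all $v$.

No ray with $u>u_\Hh$ stays in $|r-r_+|\leq s_0$, since $|\nu|$ would then grow exponentially between it and $\Hh$. After it leaves, $F\leq-c$, so it reaches $r_0$. The curve $\gamma$ is spacelike because $F<0$ on it.

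In the new gauge, $\nu=\lambda=\kappa F$, $\Omega^2=4\kappa^2|F|$ and $rD_u\phi=\nu\zeta$ on $\gamma$. On $\Hh$ we have $r\Omega^2=-4r\nu$, so $\partial_v\log(r\Omega^2)=P/r$ by \eqref{eq:r}. This derivative is unaffected by relabelling $u$. Dividing \eqref{eq:Om} by $\nu$ gives
\[
Y\Big(\partial_v\log(r\Omega^2)-\frac1r+\frac{\ee^2}{r^3}\Big)=O(\epsilon+W+w).
\]
Hence $\partial_v\log(r\Omega^2)=r_0^{-1}-\ee^2r_0^{-3}+O(\epsilon+W+w)$ on $\gamma$. The leading term tends to $-4\beta$ as $r_0\downarrow r_-$. All the claims now hold with $H=C(W+w)$, once $\epsilon$ is small in terms of $r_0$.
\end{proof}

\section{Estimates near the Cauchy horizon}
Let $t=u+v$ and $\mathcal G=\{t\geq0,\ u\leq-v_1\}$. By \eqref{eq:Ray}, $\nu<0$ and $\lambda<0$ there. Define the envelope
\[
\widehat H(v)^2=\int_{v_1}^ve^{-\beta(v-s)/4}H(s)^2\,ds,\qquad\text{so that}\qquad\widehat H\leq\eta,\quad\int_{v_1}^\infty\widehat H^2dv\leq C\eta^2.
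\]
In this section, constants are independent of $\eta$.

\begin{proposition}\label{prop:blue}
If $\eta$ is small, the solution exists in all of $\mathcal G$, and
\begin{gather}
\Omega^2\leq C\eta e^{-2\beta t},\qquad|\phi|+|Q-\ee|\leq C\eta(1+t),\label{b1}\\
|\lambda|\leq C\eta e^{-\beta t}+C\widehat H(v)^2,\qquad r\geq r_0-C\eta.\label{b2}
\end{gather}
Moreover $|\partial_u\log\Omega^2|\leq C(u)(1+t)$, with $C(u)$ locally bounded.
\end{proposition}

\begin{proof}
For $(u,v)\in\mathcal G$, let $\triangle$ be its causal past in $\mathcal G$. The base of this triangle lies on $\gamma$ and is parametrized by the interval $I=[-u,v]$, of length $t$. Norms $\|\cdot\|_p$ are taken over $I$. We make the \textbf{bootstrap assumption} that, at every point of $\triangle$,
\begin{equation}\label{boot}
\Omega^2\leq\sqrt\eta\,e^{-2\beta t},\qquad r\geq r_0-\sqrt\eta,\qquad|\phi|+|Q-\ee|\leq1+t.
\end{equation}
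Then $r$ is comparable to $r_-$, and
\begin{equation}\label{coef}
\Omega^2(1+Q^2+|\phi|^2)\leq C\sqrt\eta\,e^{-\beta t}.
\end{equation}
The bounds \eqref{b1} and \eqref{b2} improve \eqref{boot}. By continuity and Theorem \ref{thm:B}, it suffices to prove them at the vertex of any triangle on which \eqref{boot} holds.

\smallskip
\emph{Step 1: the scalar field.} For $s\in I$, let
\[
x(s)=\sup_{(u',s)\in\triangle}|rD_v\phi|(u',s)+\sup_{(-s,v')\in\triangle}|rD_u\phi|(-s,v').
\]
Suppose that a function $\ell\geq0$ on $I$ satisfies, at all $(u',v')\in\triangle$ and with $t'=u'+v'$,
\begin{equation}\label{ell}
|\lambda|\leq C\sqrt\eta\,e^{-\beta t'}+\ell(v'),\qquad|\nu|\leq C\sqrt\eta\,e^{-\beta t'}+\ell(-u').
\end{equation}
We claim that
\begin{equation}\label{key}
x(s)\leq CH(s)+C\sqrt\eta\int_Ie^{-\beta|s-s'|}x(s')\,ds'+C\ell(s)\|x\|_1.
\end{equation}
Indeed, at the point $(-s',s)$ of the ingoing ray from $\gamma$ we have $t'=s-s'$, $|D_u\phi|\leq Cx(s')$ and $|\phi|\leq H(s)+C\int_{s'}^sx$. Insert these bounds, \eqref{ell} and \eqref{coef} into the first equation of \eqref{eq:phi}, and integrate in $s'$. This bounds the first supremum. The second is treated in the same way.

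By \eqref{eq:r} and \eqref{coef}, $|\partial_u(r\lambda)|=|\partial_v(r\nu)|\leq C\sqrt\eta\,e^{-\beta t'}$. Integrating from $\gamma$ gives $|\lambda|+|\nu|\leq C\sqrt\eta$. Integrating instead from the two future edges of $\triangle$ shows that \eqref{ell} holds with
\[
\ell(s)=C\big(|\lambda|(u,s)+|\nu|(-s,v)\big).
\]
Since $r$ decreases along both edges, $\|\ell\|_1\leq C(r_0-r(u,v))\leq C\sqrt\eta$. Also $\|\ell\|_\infty\leq C\sqrt\eta$. Young's convolution inequality in \eqref{key} now gives, for small $\eta$,
\begin{equation}\label{xnorms}
\|x\|_1\leq C\|H\|_1\leq C\eta\sqrt t,\qquad\|x\|_2\leq C\big(\|H\|_2+\|H\|_1\big).
\end{equation}
Hence $|\phi|\leq C\eta(1+\sqrt t)$ throughout $\triangle$, and \eqref{eq:Q} gives $|Q-\ee|\leq C\eta(1+t)$.

\smallskip
\emph{Step 2: the conformal factor.} Let $N=\log(r\Omega^2)$. Then
\[
N(u,v)=N(u,-u)+\int_I\partial_vN|_\gamma\,ds+\iint_\triangle\partial_u\partial_vN.
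\]
Subtract the same formula for a point $(u',v')\in\triangle$, with triangle $\triangle'$ and base $I'$. The oscillation of $N$ on $\gamma$ is at most $\log4$. By \eqref{gammadata}, the integral over $I\setminus I'$ is at most $-3\beta(t-t')+\eta\sqrt{t-t'}$. The set $\triangle\setminus\triangle'$ is covered by two null strips of total width $t-t'$. By \eqref{eq:Om} and \eqref{coef}, it contributes at most $C\sqrt\eta\,(t-t')+C\|x\|_1^2$. For small $\eta$, therefore,
\begin{equation}\label{ratio}
\Omega^2(u,v)\leq C\,\Omega^2(u',v')\exp\big(-\tfrac52\beta(t-t')+C\|x\|_1^2\big).
\end{equation}
Taking $(u',v')\in\gamma$ and using $\|x\|_1^2\leq C\eta^2t$ completes the proof of \eqref{b1}. In particular,
\begin{equation}\label{better}
|\partial_u(r\lambda)|\leq C\eta e^{-\beta t}.
\end{equation}

\smallskip
\emph{Step 3: the estimate for $\lambda$ when $e^{-\beta t}\geq\widehat H(v)^2$.} Write $d=\widehat H(v)\leq1$. By the definition of $\widehat H$ and Cauchy--Schwarz,
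\[
\|H\|_1+\|H\|_2\leq Ce^{\beta t/8}d\leq Cd^{3/4}.
\]
Hence $\|x\|_1+\|x\|_2\leq Cd^{3/4}$, by \eqref{xnorms}. The term $\|x\|_1^2$ in \eqref{ratio} is then bounded, for $\triangle$ and for all its subtriangles. Integrate the second equation of \eqref{eq:Ray} from $\gamma$, where $|\lambda|\leq\Omega^2$. Using \eqref{ratio} and \eqref{b1}, we find for all $(u',v')\in\triangle$ that
\begin{equation}\label{lam}
|\lambda|(u',v')\leq C\eta e^{-2\beta t'}+C\int_{-u'}^{v'}e^{-2\beta(v'-s)}x(s)^2\,ds.
\end{equation}
The last term is at most $C\|x\|_2^2\leq Cd^{3/2}$. The first equation of \eqref{eq:Ray} gives in the same way $|\nu|\leq C\eta e^{-2\beta t'}+Cd^{3/2}$.

So \eqref{ell}, and hence \eqref{key}, also holds with the constant function $\ell=Cd^{3/2}$. Multiply this version of \eqref{key} by $e^{-\beta(v-s)/8}$ and take $L^2$ norms. The conjugated kernel is at most $C\sqrt\eta\,e^{-7\beta|s-s'|/8}$, so the integral term can again be absorbed. We obtain
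\[
\Big(\int_Ie^{-\beta(v-s)/4}x(s)^2\,ds\Big)^{1/2}\leq Cd+Cd^{3/2}d^{3/4}\leq Cd.
\]
Now \eqref{lam} at the vertex gives the first estimate in \eqref{b2}.

\smallskip
\emph{Step 4: conclusion.} If $e^{-\beta t}<\widehat H(v)^2$, choose $u_*\in[-v,u)$ with $e^{-\beta(u_*+v)}=\widehat H(v)^2$. Step 3 gives $|\lambda|(u_*,v)\leq C\widehat H(v)^2$. Integrating \eqref{better} from $u_*$ to $u$ gives the same bound at $(u,v)$. So the estimate for $\lambda$ holds throughout $\triangle$. Integrating it in $v$ gives $r_0-r\leq C\eta+C\eta^2$. This proves \eqref{b2} and closes the bootstrap.

Finally, \eqref{key} gives $x(-u)\leq CH(-u)+C\|x\|_1$. Integrating \eqref{eq:Om} along the outgoing edge of $\triangle$, we get
\[
|\partial_uN|(u,v)\leq|\partial_uN|(u,-u)+C+Cx(-u)\|x\|_1\leq C(u)(1+t).
\]
Since $\nu/r$ is bounded, the last assertion follows.
\end{proof}

\section{Continuous extension of the metric}

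\begin{proof}[Proof of Theorem \ref{thm:int}]
Existence follows from Propositions \ref{prop:gamma} and \ref{prop:blue}. We use the gauge of the last section. A relabelling of $u$ multiplies $\rho$ by a smooth positive function of $u$, which does not affect the statement.

By Proposition \ref{prop:blue}, $\Omega^2$ and $\partial_u\Omega^2$ decay exponentially in $v$, locally uniformly in $u$. Hence $\rho$ is finite and of class $C^1$, and $\rho$ and $\partial_u\rho$ tend to $0$ as $v\to\infty$, locally uniformly in $u$. By \eqref{b2}, $r(u,v)$ converges locally uniformly to a positive function $r_\infty(u)$, which is therefore continuous. Since $d\rho=\Omega^2dv+\partial_u\rho\,du$,
\begin{equation}\label{extmetric}
g=-du\,d\rho+B\,du^2+r^2g_{\mathbb S^2},\qquad B=\partial_u\rho.
\end{equation}
For $\rho\geq0$, set $B=0$ and $r=r_\infty(u)$. Then \eqref{extmetric} is a continuous Lorentzian metric across $\{\rho=0\}$.

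The chart $(u,\rho)$ is a priori only $C^1$, but the embedding can be made smooth. Use instead the smooth coordinate $\tilde\rho(u,v)=\int_{-u}^v\Omega^2(u,v')\,dv'=\rho(u,v)-\rho(u,-u)$. It differs from $\rho$ by a $C^1$ function of $u$, so the extended metric is also continuous in the coordinates $(u,\tilde\rho)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scc}]
Let $(M,\ee)$ be admissible with $\ee\neq0$, and take data with an $\epsilon$-perturbed end. For small $\epsilon$ we have $0<|\ee_f|<M_f$, so Theorems \ref{thm:ext} and \ref{thm:int} apply. Attach the region $\{\rho\geq0\}$, over a relatively compact open interval of $u$, to the maximal development. Points with $v\to\infty$ leave every compact subset of the development, because their causal pasts meet $\Sigma$ at arbitrarily large $r$. The resulting manifold is therefore Hausdorff, and it is a future $C^0$-extension.

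It remains to exhibit complete data with an exact Kerr--Schild end and admissible parameters with $\ee\ne0$. For fixed $M$, $\mm$ and $q$, all sufficiently small $\ee$ are admissible. In the two-ended case, continue a Kerr--Schild slice $\{r\geq r_1\}$ of Reissner--Nordstr\"om to a Cauchy hypersurface.

Now let $q\neq0$. On $\mathbb R^3$ take $a=\frac12$, and let $A$ vanish along the slice. Prescribe $\phi$ and $\zeta$, so that $\theta=2r\phi'-(2-F)\zeta$, and solve \eqref{constr} outwards from flat data near $r=0$. This solves all the constraints. Indeed, as $\nu\neq0$, the equation for the tangential derivative of the ingoing expansion determines the radial component of the second fundamental form, and the remaining gravitational constraint is then the first equation of \eqref{constr}.

Choose $\phi$ real and supported in $\frac12<r<1$, with
\[
\int r^2\big(\phi'^2+\tfrac12\mm^2\phi^2\big)\,dr=1,
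\]
and let $\zeta=i\tau\phi$. For $\tau=0$ we have $Q=0$ and $F\leq1$, and the data are Schwarzschild with $M=1$ for $r\geq1$. For small $\tau\ne0$, continuous dependence gives a global solution with $F<2$, so the slice is spacelike. For $r\geq1$ it is a Kerr--Schild slice of Reissner--Nordstr\"om, with $M$ close to $1$ and with small charge
\[
\ee=q\tau\int r(2-F)\phi^2\,dr\neq0.
\]
These parameters are admissible, and $r_1=\frac32$ lies in $[M,r_+)$. The data have $\nu<0$ everywhere, and so do all nearby data.
\end{proof}

\appendix
\section{The stationary profile}\label{app}

\begin{proof}[Proof of Lemma \ref{lm:ode}]
The function $\omega/f$ is analytic on $(r_-,\infty)$. Consider the real equation
\begin{equation}\label{yeq}
(r^2fy')'=r^2\big(\mm^2-\omega^2/f\big)y.
\end{equation}
It has a regular singular point at $r_+$, with both indices zero. Let $y$ be the analytic solution with $y(r_+)=1$. It depends continuously on the parameters, and it equals $1$ if $\mm=q\ee=0$. Define
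\[
\phi_*=y\exp\Big(i\int_{r_+}^r\frac\omega f\Big),\qquad\zeta_*=r\phi_*',\qquad\theta_*=f\zeta_*-2i\omega r\phi_*.
\]
Then \eqref{yeq} becomes
\[
(r^2f\phi_*')'-2i\omega r^2\phi_*'-i(r^2\omega)'\phi_*=\mm^2r^2\phi_*.
\]
Since $\omega'=q\ee/r^2$, this is the third equation of \eqref{ode}. The second follows by differentiating the definition of $\theta_*$. The two identities in the lemma hold with $z=fy'/y$.

In case (a), $\mm^2-\omega^2/f\geq k_*^2>0$ by \eqref{omegaf}. Hence $y$, $y'$ and $z$ are positive on $(r_+,\infty)$. Moreover,
\[
z'=\mm^2-\frac{\omega^2}f-\frac{z^2}f-\frac{2z}r.
\]
Fix $\epsilon\in(0,k_*)$. For large $r$, the right-hand side is at least a positive constant where $0<z\leq k_*-\epsilon$, and at most a negative constant where $z\geq k_*+\epsilon$. Hence $z\to k_*$.
\end{proof}

\end{document}
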